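\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathfrak i}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\cat}{\mathbin{\#}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
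\DeclareMathOperator{\PGL}{PGL}

\title{The anomaly of stated skein algebras at roots of unity is a Chern--Simons class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple, simply connected group and $\e$ a root of unity of odd order $\ell$, prime to the lacing number and to the order of the center of $G$. The stated skein algebra of a surface with one boundary component defines a gerbe on an open part of the variety of flat $G$-connections, equivariant under the mapping class group. We prove that in genus at least three this gerbe is the Chern--Simons class modulo $\ell$, at an explicit level, plus a multiple of the signature class and a boundary term. We deduce that the Brauer classes of skein algebras of closed surfaces are given by Matsumoto's $K_2$-extension of $G$. We also show that the determinant of the quantum intertwiner of an open book is the \'etale Chern--Simons invariant of the $3$-manifold. For hyperbolic manifolds, these determinants determine the volume.
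\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a split, simple, simply connected group $G$, a root of unity $\e$ of odd order, and a compact oriented surface $\Sigma$ with one boundary component. The stated skein algebra of $\Sigma$ at $\e$ is a family of central simple algebras, parametrized by a dense open set of representations $\pi_1(\Sigma)\to G$. The mapping class group acts on this family. In this article we compute the cohomology class of the family together with this action.

\smallskip

At the trivial representation the question is classical. The fibre there is the graph algebra of the small quantum group, and the action is Lyubashenko's projective representation. Its anomaly is a multiple of the signature class, as in the semisimple case \cite{MR95}. Moulai \cite{Mou26} computed it by two-dimensional methods for every factorizable ribbon Hopf algebra. He pointed out that the anomaly is unknown for skein algebras of unrestricted quantum groups, and proposed to study it through the graph algebras of \cite{BFR26}.

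\smallskip

For these algebras a mapping class moves the representation of $\pi_1(\Sigma)$, and the family of algebras may be nontrivial even when the action is forgotten. The anomaly is therefore an equivariant gerbe. Ganev, Jordan and Safronov proved the Azumaya property which produces this gerbe, and asked for a conceptual description of it \cite[Thm.~1.1 and Rem.~1.5]{GJS}. Kinnear \cite{Kin} proved that such gerbes belong to an invertible four-dimensional theory varying over the character stack. These results establish invertibility, but they do not compute the class.

\smallskip

Two earlier observations suggest the answer. First, a quantum torus at a root of unity is a tensor product of cyclic algebras. In a cluster chart, this product is the Galois symbol of the $K_2$-class of Fock and Goncharov \cite{FG09}. Second, Calegari, Garoufalidis and Zagier \cite{CGZ23} showed that the cyclic quantum dilogarithms of an ideal triangulation compute an \'etale Chern class on $K_3$. Both observations depend on coordinates. No chart is preserved by the mapping class group, and closed surfaces have no cluster charts.

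\smallskip

Our approach uses no coordinates. We consider representations $\rho$ with values in $G(F)$, for all fields $F$ at once. The quantum moment map shows that the Brauer class of the fibre at $\rho$ is additive under connected sum. Together with the mapping class group action, this makes it a bordism invariant, hence a homomorphism on $H_2(G(F),\Z)$. Up to $2$-torsion, that group is generated by tori with diagonal holonomy, so one computation in genus one determines the class. The equivariant class then follows from a spectral sequence and from the result of \cite{Mou26} at the trivial representation.

\subsection*{Main results and organization of the paper}

Let $d\in\{1,2,3\}$ be the lacing number of $G$. Throughout, the order $\ell\geq3$ of $\e$ is odd, and prime to $d$ and to the order of the center of $G$. We work over $k:=\Q(\e)$, and $F$ denotes any field containing $k$. Let $\Sigma_g^1$ be the surface of genus $g$ with one boundary component, $\Gamma_g^1$ its mapping class group, and $\Sigma_g$ the closed surface. Put
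\[
X_g:=\Hom(\pi_1(\Sigma_g^1),G),\qquad X_g^0:=\partial^{-1}(G^0),\qquad Y_g:=\partial^{-1}(1)=\Hom(\pi_1(\Sigma_g),G),
\]
where $\partial:X_g\to G$ is the boundary holonomy and $G^0\subset G$ is the big Bruhat cell.

\smallskip

In Section~\ref{sec:cs} we describe two classical invariants. The first is the element $W(\rho)\in K_2(F)$ attached to $\rho\in Y_g(F)$. It is the obstruction to lifting $\rho$ to Matsumoto's central extension of $G(F)$. The second is the Chern--Simons class
\[
\cs_g\in H^2([X_g^0/\Gamma_g^1],\mu_\ell),
\]
obtained by integrating the basic class of $H^4(BG)$ over the surface. Cohomology is always \'etale.

\smallskip

In Section~\ref{sec:graph} we recall the graph algebra $\cL_g:=\cL_{g,0}^\e$, which is the algebraic model of the stated skein algebra of $\Sigma_g^1$. Over $X_g^0$ it is an Azumaya algebra of degree $D:=\ell^{\,g\dim G}$. We write $\cL_\rho$ for its fibre at $\rho$.

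\smallskip

In Section~\ref{sec:brauer} we compute its Brauer class. Let $(s,t)_\e\in\Br(F)$ be the class of the cyclic algebra with relations $x^\ell=s$, $y^\ell=t$, $xy=\e yx$. Let $h_\e:K_2(F)\to\Br(F)$ be the Galois symbol $\{s,t\}\mapsto(s,t)_\e$. The fraction $\frac1{2d}$ always denotes the inverse of $2d$ modulo $\ell$.

\begin{thmintro}\label{thm:brauer}
For all $g\geq1$ and all $\rho:\pi_1(\Sigma_g)\to G(F)$, we have
\[
[\cL_\rho]=\tfrac1{2d}\,h_\e\bigl(W(\rho)\bigr)\in\Br(F).
\]
In particular, $\cL_\rho$ is a matrix algebra over $F$ if and only if $\rho$ lifts to the central extension of $G(F)$ by $K_2(F)/\ell$.
\end{thmintro}

\noindent
When $F$ is a non-archimedean local field, this central extension is the $\ell$-fold metaplectic group.

\smallskip

In Section~\ref{sec:anomaly} we include the mapping class group. The algebra $\cL_g$ with its action is a $\PGL_D$-torsor on the quotient stack $[X_g^0/\Gamma_g^1]$. The obstruction to lifting this torsor to $\SL_D$ gives a class
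\[
\alpha_g\in H^2([X_g^0/\Gamma_g^1],\mu_\infty),\qquad \mu_\infty:=\varinjlim\mu_{\ell^n},
\]
which we call the \emph{anomaly}. At a complex point $\rho$, it restricts to the class of the central extension of the stabilizer of $\rho$ formed by the intertwiners of determinant one.

\begin{thmintro}\label{thm:anomaly}
There is a class $\delta\in H^2(G^0,\mu_\infty)$, vanishing at $1$, such that for all $g\geq3$
\[
\alpha_g=\tfrac1{2d}\,\cs_g+\kappa_g+\partial^*\delta .
\]
Here $\kappa_g\in H^2(\Gamma_g^1,\mu_\ell)$ is the class of the projective representation associated with the small quantum group. The last term vanishes on $Y_g$. Over $\C$ it vanishes on all of $X_g^0$, for a suitable choice of the boundary trivialization in the definition of $\cs_g$.
\end{thmintro}

\noindent
By \cite{Mou26}, $\kappa_g$ is obtained from one fourth of the Meyer class by the change of coefficients $1\mapsto(\lambda(v^{-1})/\lambda(v))^{\pm2}$, where $\lambda$ and $v$ are the integral and the ribbon element of the small quantum group. Here and below, a sign $\pm$ depends only on conventions.

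To read Theorem~\ref{thm:anomaly} in dimension four, map a closed surface to the homotopy quotient of $Y_g(\C)$ by $\Gamma_g^1$. This gives a surface bundle over a surface, with a $G$-bundle that is flat along the fibres. The class $\cs_g$ records its instanton number modulo $\ell$, and $\kappa_g$ records its signature.

\smallskip

Section~\ref{sec:applications} contains two applications. Let $M$ be the open book with page $\Sigma_g^1$ and monodromy $\phi\in\Gamma_g^1$. A representation $\pi_1(M)\to G(F)$ is the same as a point $\rho\in X_g(F)$ fixed by $\phi$. Every closed connected oriented $3$-manifold has such a description with $g\geq3$ \cite{Mye78}, and after conjugation we may assume that $\rho\in X_g^0(F)$. Integrating the basic class over $M$ gives the \emph{\'etale Chern--Simons invariant}
\[
\mathrm{CS}_\ell(M,\rho)\in H^1(F,\mu_\ell)=F^\times/F^{\times\ell}.
\]
On the quantum side, $\phi$ acts on $\cL_\rho$ by conjugation by an intertwiner $\Lambda\in\cL_\rho^\times$, unique up to $F^\times$. Its reduced norm defines
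\[
\Delta_\e(\phi,\rho):=\Nrd(\Lambda)\otimes\tfrac1D\in F^\times\otimes\Q/\Z .
\]

\begin{thmintro}\label{thm:det}
For $g\geq3$, we have $\Delta_\e(\phi,\rho)=\pm\frac1{2d}\bigl(\mathrm{CS}_\ell(M,\rho)\otimes\frac1\ell\bigr)$.
\end{thmintro}

\begin{corintro}\label{cor:volume}
Let $G=\SL_2$ and let $F_0\subset\C$ be a number field. Let $(\phi,\rho)$ and $(\phi',\rho')$ describe, as above, two closed oriented hyperbolic $3$-manifolds with their holonomies lifted to $\SL_2(F_0)$. Suppose that $\Delta_\e(\phi,\rho)=\Delta_\e(\phi',\rho')$ over $F_0(\e)$ for roots of unity $\e$ of infinitely many prime orders. Then the two manifolds have the same volume.
\end{corintro}

The second application concerns the Kauffman bracket skein algebra $\mathcal K_A(\Sigma_g)$, where $A^2=\e$ and $A^\ell=-1$.

\begin{thmintro}\label{thm:kauffman}
Let $g\geq2$ and let $\rho:\pi_1(\Sigma_g)\to\SL_2(F)$ be absolutely irreducible. The fibre of $\mathcal K_A(\Sigma_g)$ at the character of $\rho$ has Brauer class $\pm\frac12h_\e(W(\rho))$. The division algebra of fractions of $\mathcal K_A(\Sigma_g)$, whose degree is $\ell^{3g-3}$, has order exactly $\ell$ in the Brauer group of its center.
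\end{thmintro}

\begin{remintro}
We do not treat marked points or roots of unity of even order. Corollary~\ref{cor:volume} is an arithmetic statement about determinants of intertwiners. It says nothing about the growth of their traces, which is the subject of the volume conjecture of \cite{BWY}.
\end{remintro}

\section{Representations of surface groups and the Chern--Simons class}\label{sec:cs}

The group $\pi:=\pi_1(\Sigma_g^1)$ is free on $a_1,b_1,\dots,a_g,b_g$, and the boundary loop is $\prod_i b_ia_i^{-1}b_i^{-1}a_i$. We orient the surface so that $a_i\cdot b_i=1$. The group $\Gamma_g^1$ is generated by the conjugates of the Dehn twist $b_1\mapsto b_1a_1$, and it is perfect for $g\geq3$ \cite{FM12}.

We write points of $X_1$ as pairs $(a,b)$. We write $\rho\cat\rho'\in X_{g+g'}$ for the concatenation of $\rho\in X_g$ and $\rho'\in X_{g'}$, so that $\partial(\rho\cat\rho')=\partial\rho\cdot\partial\rho'$.

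Let $T\subset G$ be the split maximal torus, $r$ its rank and $P$ its character lattice. Let $B$ be the Weyl-invariant symmetric form on cocharacters such that $B(\beta^\vee,\beta^\vee)=2$ for long roots $\beta$.

\subsection{Bordism and $K_2$}

A point $\rho\in Y_g(F)$ has a fundamental class $[\rho]\in H_2(G(F),\Z)$. The next lemma is a form of the stable classification of surface group representations (see \cite{Liv85} and \cite[Sec.~6]{DT06}).

\begin{lemma}\label{lem:bordism}
Let $\Theta$ be a function from $\coprod_{g\geq1}Y_g(F)$ to an abelian group. Suppose that $\Theta$ is invariant under the groups $\Gamma_g^1$, additive under $\cat$, and zero on all pairs $(1,b)$. Then $\Theta(\rho)=\theta([\rho])$ for a homomorphism $\theta$ on $H_2(G(F),\Z)$.
\end{lemma}

\begin{proof}
Every homology class is of the form $[\rho]$, and $[\rho\cat\rho']=[\rho]+[\rho']$. So it suffices to show that $[\rho]=0$ implies $\Theta(\rho)=0$.

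In dimension two, oriented bordism coincides with homology. Hence $\rho$ extends to a compact connected oriented $3$-manifold with boundary $\Sigma_g$. This manifold is the union of a collar of the boundary, some $1$-handles, and a handlebody. The representation induced on the boundary of the handlebody has the form
\[
\rho\cat(1,b_1')\cat\cdots\cat(1,b_m'),
\]
because the belt circles of the $1$-handles bound disks. It also kills a complete system of meridians of the handlebody. An element of $\Gamma_{g+m}^1$ carries this system to the curves $a_i$, so it carries the representation to a concatenation of pairs $(1,b)$. Therefore $\Theta(\rho)=0$.
\end{proof}

\begin{theorem}[\cite{Mat69}, \cite{Sus87}]\label{thm:matsumoto}
There is a homomorphism $H_2(G(F),\Z)\to K_2(F)$ which becomes an isomorphism after inverting $2$. For cocharacters $\xi,\eta$ of $T$, it sends the class of $(\xi(s),\eta(t))\in Y_1(F)$ to $B(\xi,\eta)\{s,t\}$.
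\end{theorem}

\noindent
More precisely, the map is an isomorphism unless $G$ is symplectic (this includes $\SL_2$). In that case it is onto, and its kernel is the third power of the fundamental ideal of the Witt ring of $F$. This kernel is $2$-primary torsion because $F$ is not formally real.

We denote by $W(\rho)\in K_2(F)$ the image of $[\rho]$. Since $K_2(F)$ is generated by symbols, we obtain:
\begin{equation}\label{eq:tori}
H_2(G(F),\Z[\tfrac12])\ \text{is generated by the classes of the pairs }(\xi(s),\eta(t)).
\end{equation}

\subsection{The variety $X_g^0$}

Since $G$ is simply connected, $\cO(X_g)$ is a factorial ring whose units are constant. So $X_g^0$ has trivial Picard group, and the Kummer sequence gives
\begin{equation}\label{eq:kummer}
H^1(X_g^0,\mu_\infty)=\cO(X_g^0)^\times\otimes\Z[\tfrac1\ell]/\Z,\qquad H^2(X_g^0,\mu_\infty)=\Br(X_g^0)[\ell^\infty].
\end{equation}
The same holds for $G^0$. We will also use that the Brauer group of a smooth irreducible variety embeds in that of its function field.

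\begin{lemma}\label{lem:units}
The group $\Gamma_g^1$ acts trivially on $\cO(X_g^0)^\times$.
\end{lemma}

\begin{proof}
We may work over $\C$. Let $Z$ be an irreducible component of the hypersurface $X_g\setminus X_g^0$. We first show that the twist $b_1\mapsto b_1a_1$ preserves $Z$.

If $a_1$ is nowhere regular semisimple on $Z$, then $Z$ is the inverse image of a hypersurface of $G$ under the coordinate $a_1$, and the claim is clear. Otherwise, consider the pairs $(\rho,z)$ such that $\rho\in Z$, $\rho(a_1)$ is regular semisimple, and $z$ belongs to the maximal torus containing $\rho(a_1)$. They form an irreducible variety. The substitution $b_1\mapsto b_1z$ does not change $\partial\rho$, so it maps this variety into $X_g\setminus X_g^0$. The image contains a dense subset of $Z$, hence it is contained in $Z$. Taking $z=\rho(a_1)$ proves the claim.

The conjugates of the twist generate $\Gamma_g^1$, so every $\phi\in\Gamma_g^1$ preserves every component. If $f$ is a unit on $X_g^0$, then $f$ and $f\circ\phi$ have the same divisor on $X_g$. Their ratio is constant, and it equals $1$ at the trivial representation.
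\end{proof}

\begin{lemma}\label{lem:section}
For some $m$, the map $\partial:X_m^0\to G^0$ has a section $\sigma$ defined over $k$.
\end{lemma}

\begin{proof}
Let $x_\beta$ denote the root subgroups. Each $\beta^\vee(s)$ is a product of elements $x_{\pm\beta}(f)$ with $f\in\Z[s^{\pm1}]$. So the tautological element of $G(\cO(G^0))$ is a product of elements $x_\beta(f)$ with $f\in\cO(G^0)$. Each of these is a commutator, since $x_\beta(f)=[\beta^\vee(2),x_\beta(f/3)]$.
\end{proof}

\subsection{The Chern--Simons class}

Write $(s)\in H^1(F,\mu_\ell)$ for the Kummer class of $s\in F^\times$. We identify $\mu_\ell^{\otimes2}$ with $\mu_\ell$ over $k$ in such a way that $(s)\cup(t)=(s,t)_\e$. In this subsection all coefficients are $\mu_\ell^{\otimes2}=\mu_\ell$.

The quadratic form $\xi\mapsto\frac12B(\xi,\xi)$ is an element of $\mathrm{Sym}^2P$. Replacing each weight by its first Chern class, we view it as a class on $BT$. It is the restriction of a class in $H^4(BG)$ which vanishes at the base point \cite{Del96}. We call $c$ this class or its opposite; the sign is fixed below. For $\SL_n$, it is the second Chern class up to sign.

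For a discrete group $\Pi$ acting trivially on a scheme $S$, we write $S\times B\Pi$ for $[S/\Pi]$. Its cohomology is computed by $\mathrm{RHom}(C_*(\Pi),R\Gamma(S))$, so it has a slant product with $H_*(\Pi,\Z)$. Pulling $c$ back to $\operatorname{Spec}F\times BG(F)$, we obtain homomorphisms
\[
H_i(G(F),\Z)\longrightarrow H^{4-i}(F),\qquad z\longmapsto c/z .
\]
For a closed oriented $3$-manifold $M$ and $\rho:\pi_1(M)\to G(F)$, we set $\mathrm{CS}_\ell(M,\rho):=c/\rho_*[M]$.

\begin{lemma}\label{lem:slant}
For a suitable sign of $c$, we have $c/[\rho]=h_\e(W(\rho))$ for all $\rho\in Y_g(F)$.
\end{lemma}

\begin{proof}
By \eqref{eq:tori}, we may assume that $\rho=(\xi(s),\eta(t))$. Let $\theta_a,\theta_b$ be the standard basis of $H^1(\Z^2,\Z)$. On $\operatorname{Spec}F\times B\Z^2$, the first Chern class of a weight $\lambda$ is
\[
\pm\bigl(\lambda(\xi)\,(s)\theta_a+\lambda(\eta)\,(t)\theta_b\bigr).
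\]
So the product of the classes of two weights $\lambda$ and $\nu$ is $\bigl(\lambda(\xi)\nu(\eta)+\lambda(\eta)\nu(\xi)\bigr)(s)\theta_a(t)\theta_b$. It follows that $c/[\rho]=\pm B(\xi,\eta)(s,t)_\e$. We choose the sign of $c$ which makes this sign positive.
\end{proof}

To integrate $c$ over a surface with boundary, we need to trivialize it on the boundary. Consider the map $G^0\times B\Z\to BG$ given by the torsor with monodromy $x$ at the point $x\in G^0$. The pullback of $c$ under this map is zero. Indeed, by homotopy invariance it suffices to check this on $T\times B\Z$. There, the first Chern class of every weight is divisible by the generator of $H^1(\Z,\Z)$, whose square is zero.

We can therefore choose a lift of $c$ to relative cohomology,
\[
\tilde c\in H^4(BG,\ G^0\times B\Z),
\]
which we call a \emph{boundary trivialization}. It can be modified by any element of $H^3(G^0\times B\Z)=H^3(G^0)\oplus H^2(G^0)$. Using the constant classes in $H^2(G^0)$, we arrange that $\tilde c$ vanishes on the pair $(\operatorname{Spec}k,\{1\}\times B\Z)$.

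The group $\pi\rtimes\Gamma_g^1$ acts on $X_g^0$ through $\Gamma_g^1$. It contains $\Z\times\Gamma_g^1$, where $\Z$ is generated by the boundary loop. The tautological representation defines a map of pairs
\[
\bigl([X_g^0/(\pi\rtimes\Gamma_g^1)],\ [X_g^0/(\Z\times\Gamma_g^1)]\bigr)\longrightarrow(BG,\ G^0\times B\Z).
\]
The source is a bundle over $[X_g^0/\Gamma_g^1]$ whose fibre has the homotopy type of $(\Sigma_g^1,\partial\Sigma_g^1)$. The edge map of its Hochschild--Serre spectral sequence is integration along the fibre, and lowers degrees by two.

\begin{definition}
The \emph{Chern--Simons class} $\cs_g\in H^2([X_g^0/\Gamma_g^1],\mu_\ell)$ is the integral along the fibre of the pullback of $\tilde c$. We write $\cs(\rho)\in\Br(F)$ for its value at $\rho\in X_g^0(F)$.
\end{definition}

\noindent
Modifying $\tilde c$ by $\gamma\in H^2(G^0)$ changes $\cs_g$ by $\pm\partial^*\gamma$. By our normalization, $\cs_g$ vanishes on the copy of $\operatorname{Spec}k\times B\Gamma_g^1$ given by the trivial representation.

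\begin{lemma}\label{lem:csadd}
Let $\rho\in X_g^0(F)$ and $\rho'\in Y_{g'}(F)$. Then $\cs(\rho')=h_\e(W(\rho'))$, and
\[
\cs(\rho\cat\rho')=\cs(\rho'\cat\rho)=\cs(\rho)+\cs(\rho').
\]
\end{lemma}

\begin{proof}
The surface $\Sigma_g^1$ defines a class in the second homology group of the mapping cone of $\partial\rho:S^1\to BG(F)$. The value $\cs(\rho)$ is the slant product of $\tilde c$ with this class. Concatenation with $\rho'$, on either side, adds the image of the absolute class $[\rho']$. So it adds $c/[\rho']$ to $\cs(\rho)$. The case $g=0$ gives $\cs(\rho')=c/[\rho']$, and Lemma~\ref{lem:slant} concludes the proof.
\end{proof}

\section{The graph algebras at roots of unity}\label{sec:graph}

\subsection{Recollections}

We follow \cite{BFR25}, \cite{BFR26} and \cite[Sec.~2]{Mou26}. These references work over $\C$ or over an algebraically closed field. All the algebras and maps below are given by formulas with coefficients in $k$, and the properties that we list descend to $k$.

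The form $(\,,)$ on $P$ is normalized so that short roots have square length $2$. By our assumptions on $\ell$, it induces a perfect pairing on $P/\ell P$. The dual pairing on cocharacters is $\frac1dB$.

Let $\cO_\e$ be the quantum coordinate algebra of $G$. The Frobenius map embeds $\cO(G)$ in $\cO_\e$ as a central Hopf subalgebra. Let $U_\e$ be the De Concini--Kac quantum group, with generators $E_i$, $F_i$ and $K_\lambda$ for $\lambda\in P$. Let $\bar U$ be its Hopf quotient by the $\ell$-th powers of all root vectors. For $y\in T(F)$, put
\[
\bar U_y:=(\bar U\otimes F)\big/\bigl(K_\lambda^\ell-\lambda(y),\ \lambda\in P\bigr).
\]
This algebra has dimension $\ell^{\dim G}$, and $u:=\bar U_1$ is the small quantum group.

We write the $R$-matrix as $R=r_a\otimes r^a$, with implicit summation and with the first leg in the positive Borel part. Its Cartan factor is $\e^{(\lambda,\nu)}$ on vectors of weights $\lambda$ and $\nu$. When one leg acts on a rational module, the other leg is a well-defined element of $U_\e$, hence of $\bar U$. In this sense we have
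\begin{equation}\label{eq:R}
(\Delta\otimes\mathrm{id})R=R_{13}R_{23},\qquad(\mathrm{id}\otimes\Delta)R=R_{13}R_{12},\qquad(S\otimes\mathrm{id})R=(\mathrm{id}\otimes S^{-1})R=R^{-1}.
\end{equation}
In $\bar U$, only powers of root vectors with exponent less than $\ell$ occur in $R$. The root vectors act by zero on Frobenius pullbacks, whose weights lie in $\ell P$. Hence, for $\varphi\in\cO(G)$,
\begin{equation}\label{eq:RFrob}
(\varphi\otimes\mathrm{id})(R)=(\mathrm{id}\otimes\varphi)(R)=\varphi(y)\quad\text{in }\bar U_y .
\end{equation}

The \emph{loop algebra} $\cL_{0,1}$ and the \emph{graph algebra} $\cL_g$ are right module-algebras for the coadjoint action, with underlying spaces $\cO_\e$ and $\cO_\e^{\otimes2g}$. We use the following facts.

\begin{enumerate}
\item[(L1)] The algebra $\cL_{g+g'}$ is the braided tensor product $\cL_g\tilde\otimes\cL_{g'}$. That is, $nm=(m\cdot r_a)(n\cdot r^a)$ for $m\in\cL_g$ and $n\in\cL_{g'}$.

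\item[(L2)] The subspace $\cO(G)^{\otimes2g}=\cO(X_g)$ is a central subalgebra of $\cL_g$ on which $u$ acts trivially, and $\cL_g$ is locally free of rank $D^2$ over it. Likewise, $\cO_\e$ and $\cL_{0,1}$ are locally free of rank $\ell^{\dim G}$ over the central subalgebra $\cO(G)$. The fibre of $\cL_g$ at the trivial representation is the graph algebra of $u$ \cite[Thms.~1.1 and 1.2]{BFR26}.

\item[(L3)] The algebra $\cL_g$ is Azumaya over $X_g^0$ \cite[Thm.~1.1]{GJS}.

\item[(L4)] The map $\Phi_{0,1}:\cL_{0,1}\to U_\e$, $\varphi\mapsto(\varphi\otimes\mathrm{id})(RR_{21})$, is a morphism of algebras which intertwines the coadjoint and adjoint actions. The Alekseev morphism
\[
\Phi_{1,0}:\cL_1\to\cO_\e\rtimes U_\e,\qquad
\ii_b(\varphi)\,\ii_a(\psi)\mapsto(r^ir^j\triangleright\varphi\triangleleft r_kr_i)\otimes r^kr_j\Phi_{0,1}(\psi),
\]
is a morphism of algebras. Here $\ii_a,\ii_b:\cL_{0,1}\to\cL_1$ are the two factors, $\triangleright$ and $\triangleleft$ are the coregular actions, and $h\psi=(h_{(1)}\triangleright\psi)h_{(2)}$ in the target \cite{BFR25,BFR26}.

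\item[(L5)] Every simple based loop $\gamma$ defines a map $\ii_\gamma:\cL_{0,1}\to\cL_g$. The group $\Gamma_g^1$ acts on $\cL_g$ by the algebra automorphisms $\ii_\gamma(\varphi)\mapsto\ii_{\phi(\gamma)}(\varphi)$ \cite{AS96,Fai}; see \cite[\S3.1]{Mou26} for the formulas.

\item[(L6)] The map $\ii_\partial$ of the boundary loop is a morphism of algebras. It equals $\mu\circ\Phi_{0,1}$, where $\mu$ is a quantum moment map. This means that $\mu(h)\,m=(m\cdot S^{-1}h_{(2)})\,\mu(h_{(1)})$ for $m\in\cL_g$ and $h$ in the image of $\Phi_{0,1}$ \cite[Thm.~7.14]{BFR25}, \cite{BFR26}.
\end{enumerate}

\noindent
The maps $\ii_\gamma$ are built from the coproduct, the antipode, the $R$-matrix and the ribbon element. The last two act trivially on Frobenius pullbacks. So for $\varphi\in\cO(G)$, the element $\ii_\gamma(\varphi)$ is the function $\rho\mapsto\varphi(\rho(\gamma))$. In particular, the action in (L5) covers the usual action on $X_g$, and $\ii_\partial$ restricts to $\partial^*$ on $\cO(G)$.

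\subsection{Connected sums}

\begin{lemma}\label{lem:inner}
Let $y\in T(F)$.
\begin{enumerate}
\item The map $\Phi_{0,1}$ induces an isomorphism from the fibre of $\cL_{0,1}$ at $y^2$ onto $\bar U_y$.
\item If $\partial\rho=y^2$, there is a morphism of algebras $j:\bar U_y\to\cL_\rho$ such that $m\cdot h=j(Sh_{(1)})\,m\,j(h_{(2)})$ for all $m\in\cL_\rho$ and $h\in\bar U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:RFrob}, the map $\cL_{0,1}\to\bar U_y$ sends $\varphi\in\cO(G)$ to $\varphi(y^2)$. So it factors through the fibre at $y^2$. The diagonal matrix coefficient of a lowest weight vector of weight $-\lambda$ is sent to $K_{-2\lambda}$. Since $\ell$ is odd, these elements generate the Cartan part of $\bar U_y$. The image is stable under the adjoint action. Acting by $E_i$ and $F_i$ on $K_{-2\varpi_i}$, where $\varpi_i$ is the fundamental weight, we see that it contains $E_i$ and $F_i$. So the map is onto, and both sides have dimension $\ell^{\dim G}$.

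(2) The map $\ii_\partial$ induces a morphism from the fibre of $\cL_{0,1}$ at $y^2$ to $\cL_\rho$. By (1), this defines $j$. By (L6), we have $j(h)m=(m\cdot S^{-1}h_{(2)})j(h_{(1)})$ for $h$ in the image of $\Phi_{0,1}$. Both sides depend only on the class of $h$ in $\bar U_y$, so the identity holds for all $h\in\bar U$. Apply it to $Sh_{(1)}$ and multiply by $j(h_{(2)})$ on the right.
\end{proof}

A moment map can be used to untwist a braided tensor product; this idea goes back to Alekseev \cite{Ale94}. We need to know the effect on central characters.

\begin{proposition}\label{prop:sum}
Let $\rho\in X_g(F)$ and $\rho'\in X_{g'}(F)$.
\begin{enumerate}
\item If $\partial\rho=y^2$ with $y\in T(F)$, then $\cL_{\rho\cat\rho'}\simeq\cL_\rho\otimes\cL_{\rho''}$, where $\rho''$ is the conjugate of $\rho'$ by $y^{\pm1}$.
\item If $\partial\rho=1$ or $\partial\rho'=1$, then $\cL_{\rho\cat\rho'}\simeq\cL_\rho\otimes\cL_{\rho'}$.
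\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $j$ be as in Lemma~\ref{lem:inner}. Define $f:\cL_{g'}\to\cL_\rho\otimes\cL_{g'}$ by
\[
f(n):=j(Sr_a)\otimes n\cdot r^a .
\]
The second identity in \eqref{eq:R} shows that $f$ is a morphism of algebras. For $m\in\cL_\rho$, the first and third identities give
\[
(m\cdot r_a)\,f(n\cdot r^a)=j(Sr_a)\,m\,j(r_c\,Sr_b)\otimes n\cdot r^ar^cr^b=j(Sr_a)\,m\otimes n\cdot r^a=f(n)\,m .
\]
So $m\otimes n\mapsto mf(n)$ is a morphism of algebras $\cL_\rho\tilde\otimes\cL_{g'}\to\cL_\rho\otimes\cL_{g'}$. As a linear map it is the right action of $R^{-1}$, so it is bijective.

If $n\in\cO(X_{g'})$ has weight $\ell\nu$, then $f(n)=\nu(y)^{-1}\otimes n$ by \eqref{eq:RFrob}. Thus $f$ acts on $\cO(X_{g'})$ as conjugation by $y^{\pm1}$. We conclude by passing to fibres and using (L1).

(2) The case $\partial\rho=1$ is (1) with $y=1$. If $\partial\rho'=1$, take $j:u\to\cL_{\rho'}$ and put $f(m):=m\cdot r_a\otimes j(r^a)$ for $m\in\cL_\rho$. By \eqref{eq:R}, $f$ is a morphism of algebras, and for $n\in\cL_{\rho'}$ we have
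\[
f(m\cdot r_a)\,(n\cdot r^a)=m\cdot r_cr_ar_b\otimes j(r^b\,Sr^a)\,n\,j(r^c)=n\,f(m).
\]
So $m\otimes n\mapsto f(m)n$ is a morphism of algebras $\cL_\rho\tilde\otimes\cL_{\rho'}\to\cL_\rho\otimes\cL_{\rho'}$. Its inverse is $m\otimes n\mapsto m\cdot r_a\otimes j(Sr^a)n$.
\end{proof}

\section{Computation of the Brauer class}\label{sec:brauer}

We use the following criterion repeatedly: a central simple algebra of degree $n$ which has a module of dimension $n$ is a matrix algebra.

\subsection{Genus one}

\begin{proposition}\label{prop:torus}
\begin{enumerate}
\item For all $b\in G(F)$, we have $[\cL_{(1,b)}]=0$.
\item For all cocharacters $\xi,\eta$ and all $s,t\in F^\times$, we have
\[
[\cL_{(\xi(s),\eta(t))}]=\tfrac1{2d}B(\xi,\eta)\,(s,t)_\e .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in G(F)$, let $\cO_x$ be the fibre of $\cO_\e$ at $x$. The subalgebra $\cO(G)$ and the elements $K_\lambda^\ell$ are central in $\cO_\e\rtimes\bar U$. So for $y\in T(F)$ there is a quotient algebra $\cH_{x,y}$ with underlying space $\cO_x\otimes\bar U_y$.

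Let $\varphi\in\cO(G)$. By (L4) and \eqref{eq:RFrob}, the images of $\ii_a(\varphi)$ and $\ii_b(\varphi)$ in $\cH_{x,y}$ are the scalars $\varphi(y^2)$ and $\varphi(yxy)$. Hence $\Phi_{1,0}$ induces a morphism of algebras
\begin{equation}\label{eq:heis}
\cL_{(y^2,\,yxy)}\longrightarrow\cH_{x,y}.
\end{equation}

(1) Take $y=1$ and $x=b$. The algebra $\cH_{b,1}=\cO_b\rtimes u$ acts on $\cO_b$. The dimension of this module is $\ell^{\dim G}$, which is the degree of $\cL_{(1,b)}$.

(2) Both sides have odd order, so we may pass to a quadratic extension and assume that $s=z^2$. Take $y=\xi(z)$ and $x=\eta(t)\xi(z)^{-2}$. The source of \eqref{eq:heis} is then the algebra in the statement.

Restriction of matrix coefficients to the Cartan part gives a surjection of algebras
\[
\cO_x\longrightarrow F[P]\big/\bigl(e_\nu^\ell-\nu(x),\ \nu\in P\bigr),
\]
where $(e_\nu)$ is the basis of the group algebra $F[P]$. The target has dimension $\ell^r$, and the kernel $J$ is stable under the action of the $K_\lambda$. Since $\cH_{x,y}$ is a free right $\cO_x$-module of rank $\ell^{\dim G}$, the left module
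\[
N:=\cH_{x,y}/\cH_{x,y}J
\]
has dimension $\ell^{\dim G+r}$.

Right multiplications by $\cO_x$ and by the $K_\lambda$ preserve $\cH_{x,y}J$. They make $N$ a right module over the quantum torus $\cT$ generated by the commuting elements $K_\lambda$ and the commuting elements $e_\nu$, with relations
\[
K_\lambda e_\nu=\e^{(\lambda,\nu)}e_\nu K_\lambda,\qquad K_\lambda^\ell=\lambda(y),\qquad e_\nu^\ell=\nu(x).
\]
Choose weights $\lambda_i$ and $\nu_i$ which form dual bases of $P/\ell P$. They exhibit $\cT$ as a tensor product of $r$ cyclic algebras. So $\cT$ is central simple of degree $\ell^r$, and
\[
[\cT]=\sum_i\bigl(\lambda_i(y),\nu_i(x)\bigr)_\e=\tfrac1d\bigl(B(\xi,\eta)(z,t)_\e-2B(\xi,\xi)(z,z)_\e\bigr)=\tfrac1{2d}B(\xi,\eta)(s,t)_\e .
\]
The last equality holds because $(z,z)_\e=(z,-1)_\e=0$ for $\ell$ odd.

By \eqref{eq:heis}, $N$ is a module over $\cL_{(\xi(s),\eta(t))}\otimes\cT^{\mathrm{op}}$. This central simple algebra has degree $\dim N$, so it is split.
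\end{proof}

\subsection{Closed surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:brauer}]
Consider the function $\rho\mapsto[\cL_\rho]$ on $\coprod_gY_g(F)$. It is defined by (L3), and its values have odd order. It is invariant under mapping classes by (L5), additive by Proposition~\ref{prop:sum}, and zero on the pairs $(1,b)$ by Proposition~\ref{prop:torus}(1). By Lemma~\ref{lem:bordism}, it is induced by a homomorphism on $H_2(G(F),\Z[\frac12])$.

By Proposition~\ref{prop:torus}(2) and Theorem~\ref{thm:matsumoto}, this homomorphism agrees with $\frac1{2d}h_\e\circ W$ on the generators \eqref{eq:tori}. This proves the formula.

The Merkurjev--Suslin theorem \cite{MS82} states that $h_\e$ induces an isomorphism $K_2(F)/\ell\to\Br(F)[\ell]$. So $\cL_\rho$ is split if and only if $W(\rho)$ vanishes in $K_2(F)/\ell$, which is the condition for $\rho$ to lift.
\end{proof}

\subsection{The whole Azumaya locus}

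\begin{proposition}\label{prop:open}
There is a class $\delta\in\Br(G^0)[\ell^\infty]$, vanishing at $1$, such that for all $g\geq1$
\[
[\cL_g]=\tfrac1{2d}\,\cs_g+\partial^*\delta\in\Br(X_g^0).
\]
After extension of scalars to $\C$, we have $\ell\delta=0$.
\end{proposition}

\begin{proof}
Put $\Theta_g:=[\cL_g]-\frac1{2d}\cs_g$, and write $\Theta(\rho)$ for its value at a point. By Theorem~\ref{thm:brauer} and Lemma~\ref{lem:csadd}, $\Theta(\rho)=0$ when $\partial\rho=1$. By Proposition~\ref{prop:sum}(2) and Lemma~\ref{lem:csadd}, $\Theta(\rho)$ is therefore unchanged when $\rho$ is concatenated, on either side, with a representation of trivial boundary holonomy.

Let $\sigma$ be the section of Lemma~\ref{lem:section}, and put $\delta:=\sigma^*\Theta_m$. Then $\delta(1)=0$. Let $\rho\in X_g^0(F)$ and $x:=\partial\rho$. Since $x^{-1}$ is a product of commutators in $G(F)$, there is a representation $\rho'$ with $\partial\rho'=x^{-1}$. Both $\rho'\cat\sigma(x)$ and $\rho\cat\rho'$ have trivial boundary holonomy. Hence
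\[
\Theta(\rho)=\Theta\bigl(\rho\cat\rho'\cat\sigma(x)\bigr)=\Theta(\sigma(x))=\delta(x).
\]
Taking for $\rho$ the generic point of $X_g^0$, we get $\Theta_g=\partial^*\delta$.

It follows that $\ell[\cL_\rho]=\ell\delta(\partial\rho)$ for all $\rho\in X_g^0(F)$. Let $y$ be the generic point of $T_\C$. Apply Proposition~\ref{prop:sum}(1) to $\sigma(y^2)$ and $\sigma(y^{-2})$. Conjugation by $y$ fixes $y^{-2}$, so we obtain
\[
\ell\delta(y^2)+\ell\delta(y^{-2})=0 .
\]
The $n$-th power map of $T_\C$ acts by $n^2$ on $\Br(T_\C)\simeq\bigwedge^2P\otimes\Q/\Z$. So the restriction of $8\ell\delta$ to $T_\C$ is zero. Since $\delta$ has odd order and $\Br(G^0_\C)=\Br(T_\C)$, we conclude that $\ell\delta=0$ over $\C$.
\end{proof}

\section{Computation of the anomaly}\label{sec:anomaly}

\begin{proof}[Proof of Theorem~\ref{thm:anomaly}]
Write $\Gamma:=\Gamma_g^1$. By \eqref{eq:kummer} for $G^0$, the class $\delta$ of Proposition~\ref{prop:open} is an element of $H^2(G^0,\mu_\infty)$. The map $\partial$ is $\Gamma$-invariant, so we can form
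\[
\alpha':=\alpha_g-\tfrac1{2d}\cs_g-\partial^*\delta\in H^2([X_g^0/\Gamma],\mu_\infty).
\]
We locate $\alpha'$ in the spectral sequence
\[
H^p\bigl(\Gamma,H^q(X_g^0,\mu_\infty)\bigr)\Longrightarrow H^{p+q}([X_g^0/\Gamma],\mu_\infty).
\]

\smallskip\noindent
\textsc{Step 1.} Under \eqref{eq:kummer}, the image of $\alpha_g$ in $H^2(X_g^0,\mu_\infty)$ is the Brauer class $[\cL_g]$. So the image of $\alpha'$ is zero, by Proposition~\ref{prop:open}.

\smallskip\noindent
\textsc{Step 2.} By \eqref{eq:kummer} and Lemma~\ref{lem:units}, $\Gamma$ acts trivially on $H^1(X_g^0,\mu_\infty)$. Since $\Gamma$ is perfect, we get $H^1(\Gamma,H^1(X_g^0,\mu_\infty))=0$.

\smallskip\noindent
\textsc{Step 3.} We have $H^0(X_g^0,\mu_\infty)=\mu_\infty(k)=\mu_\ell$. By the first two steps, $\alpha'$ is the pullback of a class $\kappa_g\in H^2(\Gamma,\mu_\ell)$.

To identify $\kappa_g$, restrict to the trivial representation, which is fixed by $\Gamma$. There $\cs_g$ and $\partial^*\delta$ vanish, and by (L2) the fibre of $\cL_g$ is the graph algebra of $u$. So the image of $\kappa_g$ in $H^2(\Gamma,\C^\times)$ is the class of the projective representation associated with $u$. This image determines $\kappa_g$, because $\Gamma$ is perfect.

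\smallskip
This proves the formula. The term $\partial^*\delta$ vanishes on $Y_g$ because $\delta(1)=0$. Over $\C$, the class $\delta$ lies in $H^2(G^0_\C,\mu_\ell)$ by Proposition~\ref{prop:open}. Modifying $\tilde c$ by $\pm2d\,\delta$ then absorbs it into $\cs_g$, for all $g$ at once.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Determinants of intertwiners and the volume}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The pair $(\phi,\rho)$ defines a map $\operatorname{Spec}F\times B\Z\to[X_g^0/\Gamma_g^1]$. We pull back the identity of Theorem~\ref{thm:anomaly}, and take its slant product with the generator of $H_1(\Z,\Z)$. This gives an identity in
\[
H^1(F,\mu_\infty)\subset F^\times\otimes\Q/\Z .
\]
The class $\kappa_g$ contributes zero, because $\Z$ has no cohomology in degree two. The class $\partial^*\delta$ contributes zero, because it is pulled back from $\operatorname{Spec}F$.

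The contribution of $\alpha_g$ is, up to sign, the class of the $\mu_D$-torsor of elements of reduced norm one which implement the automorphism $\phi$ of $\cL_\rho$. These elements are the products $\Nrd(\Lambda)^{-1/D}\Lambda$. So the contribution is $\pm\Nrd(\Lambda)\otimes\frac1D$.

The contribution of $\cs_g$ is the slant product of $\tilde c$ with the fundamental class of the mapping torus of $\phi$, relative to its boundary. The boundary torus is mapped to $B\Z$ by its projection onto $\partial\Sigma_g^1$. The open book $M$ is obtained by gluing in the mapping cylinder of this projection, which is a solid torus. So the relative class is the image of the absolute class $\rho_*[M]$, and the contribution is $\pm c/\rho_*[M]=\pm\mathrm{CS}_\ell(M,\rho)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
We use the following facts about a number field $F_0$.
\begin{itemize}
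\item The group $K_3(F_0)$ is finitely generated, and its Milnor part is killed by $2$ \cite{Wei13}.
\item The Hurewicz map $K_3(F_0)\to H_3(\SL(F_0),\Z)$ is onto \cite{Sus91}.
\item For an odd prime $\ell$, the \'etale Chern class $K_3(F_0)/\ell\to H^1(F_0,\mu_\ell^{\otimes2})$ is injective \cite{Lev89,MS90}. By definition, it is the Hurewicz map followed by the slant product with the second Chern class.
\end{itemize}

Let $z\in K_3(F_0)$ lift the difference of the fundamental classes of the two manifolds. Let $\ell>3$ be one of the given primes, unramified in $F_0$, and put $F:=F_0(\e)$. Then $\mathrm{Gal}(F/F_0)=(\Z/\ell)^\times$ and $\mu_\infty(F)=\mu_\ell$.

Let $w$ be the restriction of the Chern class of $z$ to
\[
H^1(F,\mu_\ell^{\otimes2})=(F^\times/F^{\times\ell})\otimes\mu_\ell .
\]
The kernel of $F^\times/F^{\times\ell}\to F^\times\otimes\Q/\Z$ is generated by roots of unity. So the hypothesis and Theorem~\ref{thm:det} show that $w\in\mu_\ell\otimes\mu_\ell$. The element $w$ is Galois invariant, and $\mu_\ell\otimes\mu_\ell$ has no nonzero invariants since $\ell>3$. Hence $w=0$.

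The degree of $F/F_0$ is prime to $\ell$, so the Chern class of $z$ vanishes over $F_0$. Thus $z$ is divisible by $\ell$. This holds for infinitely many primes, so $z$ is torsion. Finally, the volume of a closed hyperbolic $3$-manifold is the value on its fundamental class of a homomorphism $H_3(\SL(\C),\Z)\to\mathbb R$, a fixed multiple of the Borel regulator \cite{NY99}. This homomorphism vanishes on torsion.
\end{proof}

\subsection{The Kauffman bracket skein algebra of a closed surface}

Let $G=\SL_2$ and $g\geq2$. We use the following facts.
\begin{enumerate}
\item[(K1)] The Chebyshev--Frobenius map identifies the center of $\mathcal K_A(\Sigma_g)$ with the coordinate ring of the character variety. Over the irreducible characters, the algebra is Azumaya of degree $\ell^{3g-3}$ \cite{BW16,FKL19,GJS,KK}.

\item[(K2)] Wilson loops define a morphism from $\mathcal K_A(\Sigma_g^1)$ to the invariant part of $\cL_g$. It sends the Chebyshev--Frobenius elements to the corresponding trace functions in $\cO(X_g)$ \cite{Bon19,KK}. It sends the kernel of the surjection $\mathcal K_A(\Sigma_g^1)\to\mathcal K_A(\Sigma_g)$ into the left ideal generated by the elements $\ii_\partial(\varphi)-\varphi(1)$ \cite[Sec.~7]{BFR25}.

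\item[(K3)] The variety $Y_g$ is geometrically irreducible \cite{RBC96}. Its open subset $Y_g^{\mathrm{irr}}$ of irreducible representations is smooth.
\end{enumerate}
The last part of (K2) expresses that sliding a strand over the capping disk inserts the boundary holonomy. The opposite convention for stacking links replaces $\mathcal K_A$ by its opposite algebra, which accounts for the sign in Theorem~\ref{thm:kauffman}.

For $\rho\in Y_g(F)$, Lemma~\ref{lem:inner} gives a morphism $j:u\to\cL_\rho$. Put $N_\rho:=\cL_\rho\otimes_uF$, where $F$ is the trivial $u$-module.

\begin{lemma}\label{lem:free}
At the generic point $\rho$ of $Y_g$, we have $\dim N_\rho=\ell^{6g-3}$.
\end{lemma}

\begin{proof}
The dimension of $N_\rho$ is upper semicontinuous on $Y_g$. It is bounded below by the rank of right multiplication on $\cL_\rho$ by an integral of $u$, and this rank is lower semicontinuous. If $\cL_\rho$ is a free right $u$-module, both numbers equal $\ell^{6g-3}$. So it suffices to find one point at which $\cL_\rho$ is free.

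Choose $y\in T(\C)$ with $y^2$ regular, and let $\rho_0$ be the concatenation of $g$ copies of $(1,y^2)$. Consider the quotient of $\cL_{(1,y^2)}$ by the left ideal generated by the elements $\ii_a(\varphi)-\varphi(1)$. As a $u$-module it is the fibre of $\cL_{0,1}$ at $y^2$. By Lemma~\ref{lem:inner}, this is $\bar U_y$ with the adjoint action. Taking braided tensor products, we find that
\[
\cL_{\rho_0}=\End(V),\qquad V:=\bar U_y^{\otimes g},
\]
compatibly with the actions of $u$. The natural action of $u$ on $V$ and the action through $j$ induce the same action on $\End(V)$, so they differ by a character of $u$. It is therefore enough to show that $V$ is free for the natural action.

The algebra $\bar U_y$ is a sum of matrix algebras $\End(L)$, where $L$ is a simple highest weight module of dimension $\ell$. As a $u$-module, $\End(L)$ is the tensor product of a highest weight module and a lowest weight module. So it is generated by the product of the two extremal vectors, which has weight zero. Since $\dim\End(L)=\ell^2$, it is the module induced from the trivial character of the Cartan part $u^0\subset u$. It is also free over $u^0$. Hence $\End(L)\otimes\End(L')$ is induced from a free $u^0$-module, so it is free over $u$. Since $g\geq2$, the module $V$ is free.
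\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kauffman}]
Write $\mathcal K_\rho$ for the fibre of $\mathcal K_A(\Sigma_g)$ at the character of $\rho$. First let $\rho$ be the generic point of $Y_g$. The invariant elements of $\cL_g$ commute with $j(u)$, so they act on $N_\rho$ by right multiplication. By (K2), this makes $N_\rho$ a module over $\cL_\rho\otimes\mathcal K_\rho^{\mathrm{op}}$.

By (K1), this algebra is central simple of degree $\ell^{3g}\ell^{3g-3}$. By Lemma~\ref{lem:free}, it is split. Since $Y_g^{\mathrm{irr}}$ is smooth and irreducible, the two Azumaya algebras have the same class on all of $Y_g^{\mathrm{irr}}$. Theorem~\ref{thm:brauer} now gives the formula for every absolutely irreducible $\rho$.

The generic character is realized by a representation over an extension of degree a power of $2$ of its field of definition. The class of the division algebra has odd order, so it is killed by $\ell$. To see that its order is exactly $\ell$, take $F=\C(s,t)$ and
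\[
\rho=\bigl(\mathrm{diag}(s,s^{-1}),\mathrm{diag}(t,t^{-1})\bigr)\cat(1,b)\cat\cdots\cat(1,b),
\]
where $b\in\SL_2(\C)$ has nonzero off-diagonal entries. This representation is absolutely irreducible, and $W(\rho)=2\{s,t\}$. So $[\mathcal K_\rho]=\pm(s,t)_\e$, which has order $\ell$. The class of $\mathcal K_A(\Sigma_g)$ on the smooth variety of irreducible characters therefore has order $\ell$, and so does its generic fibre.
\end{proof}

\end{document}
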